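\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\rad}{\mathfrak{r}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ad}{\operatorname{ad}}

\title[On $CR$ contractions and Shilov boundaries]{On $CR$ contractions and the Shilov boundaries of symmetric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a compact, real analytic, strictly pseudoconvex and Levi generating $CR$ manifold of arbitrary codimension, having an automorphism with an attracting fixed point, is the Shilov boundary of a bounded symmetric domain. For simply connected manifolds one germ of contraction suffices. We give applications to the compactifications of quadrics and to algebraic $CR$ manifolds.
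\end{abstract}

\section*{Introduction}
This paper concerns the problem of recognizing the most symmetric $CR$ manifolds without assuming that they are homogeneous. The Shilov boundaries of bounded symmetric domains are the basic examples of the symmetric $CR$ manifolds of Kaup and Zaitsev \cite{KZ00}. When the domain has no factor of tube type, they are also standard $CR$ manifolds in the sense of \cite{MN00}, and they have the $J$-property studied by Altomani, Medori and Nacinovich in \cite{AMN}.

In codimension one these Shilov boundaries are the spheres, and the problem is well understood. By the work of Webster, Lee and Schoen \cite{We77,Lee96,Sch95}, the sphere is the only compact strictly pseudoconvex $CR$ manifold of hypersurface type with a noncompact automorphism group. It is also the only compact simply connected spherical one \cite{BS76}. In higher codimension, the global results known to us assume homogeneity, or that the manifold is locally standard; see \cite{MN00,MN01,GH07}.

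Several features of the hypersurface case disappear in higher codimension. The Levi form has moduli and may vary from point to point, so that no Cartan connection is available in general. A strictly pseudoconvex germ with a contraction need not be a quadric (Example~\ref{ex:model}). Most quadrics do not come from symmetric domains. Finally, a noncompact automorphism group does not imply homogeneity, even for manifolds which are not products (Example~\ref{ex:noncompact}).

We show that a single contraction nevertheless determines a compact manifold. Our main result, Theorem~\ref{thm:main}, says that \emph{a compact real analytic $CR$ manifold of any codimension, which is strictly pseudoconvex and Levi generating, has an automorphism with an attracting fixed point if and only if it is the Shilov boundary of a bounded symmetric domain.} Nothing is assumed on its topology or on the type of its Levi form. If the manifold is simply connected, the contraction need only be defined near one point.

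In \S\ref{sec:1} we fix the notation and state the theorem. In \S\ref{sec:2} we show that a germ with a contraction is weighted homogeneous, as Kim and Yoccoz \cite{KY11} did for hypersurfaces. In \S\ref{sec:3} we prove that the complement of the basin of a contraction is thin, and that polynomial curves in the basin have limits. The method is reflection along Segre chains \cite{BER96,BER99}; the closest earlier statement is the continuation theorem of Hill and Shafikov \cite{HS05}, where the target is compact. The algebraic facts that we need are collected in \S\ref{sec:4}. For quadrics they go back to \cite{KMO70,TK83}.

The core of the proof is \S\ref{sec:5}. We show that an infinitesimal automorphism with a source also has a sink. The translations of highest weight at the sink are new symmetries at the source, and they allow us to equalize the rates of contraction. Applications and examples are given in \S\ref{sec:6}.

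Real analyticity is used in an essential way in \S\ref{sec:3}. We do not know whether the theorem holds for smooth manifolds, nor whether the contraction can be replaced by any sequence of automorphisms collapsing an open set to a point.

\section{$CR$ manifolds, quadrics, Shilov boundaries}\label{sec:1}
\subsection{Strictly pseudoconvex $CR$ manifolds}
All $CR$ manifolds will be connected and real analytic. $CR$ maps and infinitesimal automorphisms will be real analytic too. Let $M$ have $CR$ dimension $n\geq1$ and $CR$ codimension $k\geq1$, and set $\nu=n+k$. Locally $M$ is a generic submanifold of $\C^\nu$. Its infinitesimal automorphisms are then identified with the holomorphic vector fields whose flows, in real time, preserve $M$.

Let $HM$ be the complex tangent bundle, $J$ its complex structure, and $NM=TM/HM$. The vector valued Levi form is
\[
\mathcal L_x(v)=[V,JV]_x \bmod H_xM\ \in N_xM,
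\]
where $V$ is a local section of $HM$ with $V_x=v$.

\begin{dfn}
We say that $M$ has property (P) if, at every $x\in M$, it is
\begin{enumerate}
\item \emph{strictly pseudoconvex}: $\xi\circ\mathcal L_x$ is positive definite for some $\xi\in N^*_xM$;
\item \emph{Levi generating}: the values of $\mathcal L_x$ span $N_xM$.
\end{enumerate}
\end{dfn}

Such a manifold is Levi nondegenerate and of finite type. For $k=1$, (P) is the usual strict pseudoconvexity. The bracket $\Lambda^2H_xM\to N_xM$ is onto, and hence:
\begin{equation}\label{eq:sums}
\parbox{0.85\linewidth}{if an infinitesimal automorphism vanishes at $x$, each eigenvalue of its linear part on $N_xM$ is a sum of two of its eigenvalues on $H_xM\otimes\C$.}
\end{equation}

\begin{dfn}
A \emph{$CR$ contraction} at $p\in M$ is a germ of $CR$ automorphism of $(M,p)$ whose differential at $p$ has all its eigenvalues of modulus less than $1$.
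\end{dfn}

\subsection{Quadrics and Siegel domains}\label{sec:1.2}
A Hermitian map $\Phi:\C^n\times\C^n\to\C^k$, linear in the first variable, defines the quadric
\[
Q_\Phi=\{(z,w)\in\C^n\times\C^k\mid \im w=\Phi(z,z)\}.
\]
We only consider quadrics with property (P). The convex hull $\Gamma$ of the values $\Phi(z,z)$ is then a closed cone, containing no line, with nonempty interior $\Omega$. The Siegel domain
\[
D_\Phi=\{(z,w)\mid \im w-\Phi(z,z)\in\Omega\}
\]
is convex, and biholomorphic to a bounded domain.

We recall from \cite{KW65} the following facts. The Shilov boundary $S$ of a bounded symmetric domain $D$, in its Harish-Chandra realization, is a compact real analytic generic submanifold. The identity component of $\mathrm{Aut}(D)$ acts transitively on $S$ by $CR$ automorphisms. The manifold $S$ has property (P) exactly when $D$ has no factor of tube type. In this case a Cayley transform maps $D$ onto some $D_\Phi$, and a dense open subset of $S$ onto $Q_\Phi$. Since biholomorphic Siegel domains are linearly equivalent \cite{KMO70}, every symmetric $D_\Phi$ is obtained in this way.

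\subsection{The main theorem}
\begin{thm}\label{thm:main}
Let $M$ be a compact real analytic $CR$ manifold with property {\rm(P)}. The following are equivalent:
\begin{enumerate}
\item $M$ is $CR$ isomorphic to the Shilov boundary of a bounded symmetric domain without factors of tube type;
\item some $CR$ automorphism of $M$ is a contraction at one of its fixed points;
\item some open subset of $M$ is $CR$ isomorphic to an entire quadric $Q_\Phi$;
\item $M$ is simply connected, and there is a $CR$ contraction at some point of $M$.
\end{enumerate}
\end{thm}

By \S\ref{sec:1.2}, (1) implies (3). It also implies (2), because the dilations of $D_\Phi$ act on $S$. The other implications are proved in Corollary~\ref{cor:sc} and \S\ref{sec:5.2}.

\section{Weighted homogeneous models}\label{sec:2}
We use two gradings of the polynomials on $\C^n\times\C^k$. The \emph{degree} is $1$ for $z_i,\bar z_i$ and $2$ for $w_j,\bar w_j$. The \emph{weight} is defined by a choice of positive real numbers: $a_i$ for $z_i,\bar z_i$ and $b_j$ for $w_j,\bar w_j$. Both extend to vector fields, with $\partial/\partial z_i$ of degree $-1$ and weight $-a_i$, and so on. The fields $Y$ of weight $c$ are those with $[E,Y]=cY$, where
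\[
E=\sum a_iz_i\frac{\partial}{\partial z_i}+\sum b_jw_j\frac{\partial}{\partial w_j}
\]
is the \emph{Euler field}. Its flow consists of the \emph{dilations}.

\begin{dfn}
A \emph{model} is a submanifold
\[
Q=\{\im w_j=P_j(z,\bar z,\re w),\ 1\leq j\leq k\}\subset\C^\nu,
\]
where $P_j$ is a real polynomial, homogeneous of weight $b_j$, and $P=\Phi(z,z)+(\text{terms of degree}\geq3)$, with $Q_\Phi$ having property (P).
\end{dfn}

The conditions on the weights are homogeneous linear equations with integral coefficients. Thus a model can always be given positive integral weights.

\begin{lem}\label{lem:nf}
Let $M$ have property {\rm(P)} and let $g$ be a $CR$ contraction at $p$. There are holomorphic coordinates centered at $p$ in which $M$ is the germ of a model $Q$, and:
\begin{enumerate}
\item the $a_i$ and the $b_j$ are the numbers $-\log|\lambda|$, for the eigenvalues $\lambda$ of $dg_p$ on the complex space $H_pM$ and on $N_pM$, respectively;
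\item $g$ is a polynomial automorphism of $\C^\nu$, commuting with the dilations and preserving $Q$, whose iterates converge to $0$;
\item the eigenvalues of $g^*$ on the vector fields of weight $c$ have modulus $e^{-c}$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $T_pM$ spans $\C^\nu$, the holomorphic extension of $g$ is a contraction, with eigenvalues $\lambda_1,\dots,\lambda_\nu$. By the Poincar\'e-Dulac theorem (see \cite[\S25]{Ar88}) there are coordinates $Z$ in which $g$ is a polynomial map commuting with $\mathrm{diag}(\lambda_1,\dots,\lambda_\nu)$, the semisimple part of $dg_p$. Give $Z_j$ and $\bar Z_j$ the weight $-\log|\lambda_j|$. Then $g$ commutes with the dilations. So does $g^{-1}$, which is therefore polynomial, and the iterates of $g$ converge to $0$ on all of $\C^\nu$.

The polynomials in $Z,\bar Z$ of weight $c$ form a finite dimensional $g^*$-invariant space. Filtering it by the order of vanishing, we see that the eigenvalues of $g^*$ on it have modulus $e^{-c}$. The same argument applies to vector fields, and gives (3).

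Let $I\subset\C[[Z,\bar Z]]$ be the ideal of $M$. For every $C$, its image modulo the terms of weight greater than $C$ is $g^*$-invariant, and hence is the sum of its homogeneous parts. As $I$ is closed for the Krull topology, it is stable under the Euler field $E$. Thus $E$ is tangent to $M$.

The subspaces $H_pM\subset T_pM$ are invariant under the linear part of $E$, which is diagonalizable with real eigenvalues. Therefore we can choose homogeneous linear coordinates $z,w$ with $T_pM=\{\im w=0\}$. Then $M$ is a graph $\im w=P(z,\bar z,\re w)$, with $P$ vanishing to the second order. By invariance, $P_j$ is homogeneous of weight $b_j$, hence a polynomial. Its pluriharmonic part of degree $2$ is removed by a homogeneous substitution $w_j\mapsto w_j-q_j(z)$. The remaining part of degree $2$ is, up to a constant factor, the Levi form at $p$. Finally $g(Q)=Q$, because this is true near $0$ and $g$ commutes with the dilations.
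\end{proof}

\begin{exam}\label{ex:model}
The equations $\im w_1=|z_1|^2$, $\im w_2=|z_2|^2+|z_1|^4$ define a model, with $(a_1,a_2)=(1,2)$ and $(b_1,b_2)=(2,4)$. With $\omega_j=i\,dz_j\wedge d\bar z_j$, it has characteristic forms $\theta_1,\theta_2$ such that $d\theta_1=\omega_1$ and $d\theta_2=\omega_2+4|z_1|^2\omega_1$. The form $\theta=\theta_2-4|z_1|^2\theta_1$ has a Levi form of rank one, and $\theta\wedge(d\theta)^2\neq0$ for $z_1\neq0$. This cannot happen on $Q_\Phi$, which is a product of two hypersurfaces of $\C^2$. Hence the germ at $0$ is not equivalent to a quadric.
\end{exam}

\section{Compactifications of models}\label{sec:3}
\subsection{Continuation along Segre chains}
\begin{lem}\label{lem:segre}
Let $M\subset\C^\nu$ be a generic submanifold with property {\rm(P)}, and $0\in M$. There is a ball $V$ centered at $0$ such that, for all $x\in M\cap V$:
\begin{enumerate}
\item every germ $Y$ at $x$ of infinitesimal automorphism extends holomorphically to $V$, and is determined by a jet of fixed order at $x$;
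\item if $F$ is a germ at $x$ of biholomorphism mapping $M$ into a model, then each component of $F$ is a root of a nonzero polynomial with coefficients in $\mathcal O(V)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal M=\{(Z,\zeta)\mid\rho(Z,\zeta)=0\}$ be the complexification of $M$, in a small neighborhood of $0$. It carries the complexified $CR$ fields $L_1,\dots,L_n$, which annihilate $\zeta$, and $\bar L_1,\dots,\bar L_n$, which annihilate $Z$. For $x\in M$ and $t=(t^1,\dots,t^m)\in(\C^n)^m$ near $0$, start from $(x,\bar x)$ and follow for unit time the fields $t^1\cdot L$, $t^2\cdot\bar L$, $t^3\cdot L$, and so on. Let $\gamma_j(x,t)$ be the point reached after $j$ steps, and $v(x,t)$ the $Z$-component of $\gamma_m(x,t)$.

Since $M$ is of finite type, for some $r$ the map $\gamma_r(0,\cdot)$ is a submersion at points $t'$ arbitrarily close to $0$ (see \cite[Ch.~X]{BER99}). Append to such a $t'$ a zero step, and then the opposites of its steps in the reverse order. We obtain $m$ and a point $t^0$, in a polydisc $\Delta$ as small as we wish, such that $v(0,\cdot)$ is a submersion at $t^0$ and
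\begin{equation}\label{eq:loop}
v(x,st^0)=x\quad\text{for all $x$ near $0$ and }0\leq s\leq1.
\end{equation}
By the inverse function theorem with parameters, there are balls $V,W$ about the origins and, for each $x\in M\cap V$, an open holomorphic embedding $\sigma_x:V\times W\to\Delta$, with
\[
v(x,\sigma_x(Z,\omega))=Z,\qquad\sigma_x(x,0)=t^0.
\]
If $f$ is a holomorphic germ at $x$, by \eqref{eq:loop} the function $f(v(x,t))$ is holomorphic near the whole segment $[0,t^0]$. Thus a polynomial identity for it, with coefficients in $\mathcal O(\Delta)$, holds near $t^0$ as soon as it holds near $t=0$.

(1) Near $(x,\bar x)$ in $\mathcal M$ we have $\rho_Z\cdot Y(Z)+\rho_\zeta\cdot\bar Y(\zeta)=0$. Apply the $\bar L_i$ to this identity. By Levi nondegeneracy, the rows of $\rho_Z$ and of the $\bar L_i\rho_Z$ span $\C^\nu$. Hence $Y(Z)$ is a linear function of the $1$-jet of $\bar Y$ at $\zeta$, with coefficients holomorphic on a fixed neighborhood of $0$ in $\mathcal M$. Differentiating along lifts of the $\partial/\partial Z_j$, we express in the same way the $l$-jet of $Y$ at $Z$ by the $(l+1)$-jet of $\bar Y$ at $\zeta$. The conjugate relations hold too. Each step of a chain leaves either $Z$ or $\zeta$ fixed. Therefore $Y(v(x,t))$ is a linear combination of the $m$-jets of $Y$ at $x$ and of $\bar Y$ at $\bar x$, with coefficients in $\mathcal O(\Delta)$. The substitution $t=\sigma_x(Z,0)$ proves (1).

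(2) Let $\rho'=0$ be the polynomial equations of the model. Near $(x,\bar x)$ in $\mathcal M$,
\[
\rho'(F(Z),\bar F(\zeta))=0,\qquad\rho'_\zeta(F(Z),\bar F(\zeta))\cdot\bar L_i\bar F=0.
\]
By Levi nondegeneracy at $F(x)$, we can select $\nu$ of these equations whose Jacobian with respect to $F(Z)$ is invertible. Differentiating up to $l$ times, we get a square polynomial system for the $l$-jet of $F$ at $Z$, whose Jacobian is block triangular and invertible. Its coefficients are polynomials in the $(l+1)$-jet of $\bar F$ at $\zeta$ and in functions holomorphic on a fixed neighborhood of $0$ in $\mathcal M$. There are conjugate systems for $\bar F$.

A solution of a square polynomial system, at which the Jacobian is not zero, is algebraic over the field of the coefficients. By recurrence on $j$, all derivatives of $F$ and $\bar F$, evaluated at $\gamma_j(x,t)$, are thus germs at $t=0$ algebraic over the field of fractions of $\mathcal O(\Delta)$. So each component $f$ of $F$ satisfies an identity
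\[
\sum_ic_i(t)f(v(x,t))^i=0,
\]
with $c_i\in\mathcal O(\Delta)$ not all zero. We substitute $t=\sigma_x(Z,\omega)$, choosing a small $\omega$ for which some $c_i(\sigma_x(\cdot,\omega))$ does not vanish identically.
\end{proof}

We may shrink $V$, and shall assume that $M\cap V$ is diffeomorphic to a ball. By (1), the germs of infinitesimal automorphisms of a manifold with property (P) form a locally constant sheaf, with finite dimensional stalks. In particular, on a simply connected manifold every germ extends uniquely to a global infinitesimal automorphism.

\subsection{The complement of a model}
\begin{prop}\label{prop:comp}
Let $M$ be compact with property {\rm(P)}, and let $F:B\to Q$ be a $CR$ isomorphism of an open subset of $M$ onto an entire model. Then:
\begin{enumerate}
\item $B$ is dense, and $M$ is simply connected;
\item if $c:(0,\infty)\to Q$ is a polynomial curve, then $F^{-1}(c(s))$ has a limit in $M$ as $s\to\infty$, and its velocity is $O(s^{-1-\delta})$ for some $\delta>0$.
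\end{enumerate}
\end{prop}

\begin{proof}
Since $Q$ is closed and $F^{-1}$ is continuous, the graph of $F$ is closed in $M\times\C^\nu$. Fix $y\in\bar B$, a local generic embedding with $y=0$, and $V$ as in Lemma~\ref{lem:segre}. Let $B'$ be a component of $B\cap V$. On $B'$, the components of $F$ satisfy equations $R_j(Z,F_j)=0$, with $R_j\in\mathcal O(V)[T]$ nonzero. We take the $R_j$ of minimal degree. The product $h$ of their leading coefficients and discriminants is then not identically zero.

The real analytic set $\Sigma=M\cap\{h=0\}$ has codimension at least two in $M\cap V$. Indeed, otherwise it contains a hypersurface of $M$. By finite type, $HM$ is transversal to this hypersurface at some point. Near that point the hypersurface is generic in $\C^\nu$, and this forces $h=0$. Hence $U=(M\cap V)\setminus\Sigma$ is connected and dense in $M\cap V$.

The set $B'\cap U$ is open and nonempty. It is closed in $U$, because the roots of the $R_j$ are locally bounded on $U$ and the graph of $F$ is closed. Thus $U\subset B'$, and $B\cap V=B'$ is connected and dense in $M\cap V$. It follows that $\bar B$ is open, so that $\bar B=M$. Moreover, $M$ is covered by simply connected open sets in which $B$ is connected and dense. Therefore every loop of $M$ is homotopic to a loop of $B\simeq\R^{2n+k}$. This proves (1).

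We use the basic properties of semianalytic sets, for which see \cite{BM88}. The set
\[
\{(Z,T)\in U\times\C^\nu\mid R_j(Z,T_j)=0,\ 1\leq j\leq\nu\}
\]
is semianalytic in $V\times(\C\mathbb P^1)^\nu$, and is an unramified covering of $U$. The graph of $F|_U$ is one of its connected components, and the graph of $F|_{B\cap V}$ is the closure of this component in $V\times\C^\nu$. Hence both are semianalytic in $V\times(\C\mathbb P^1)^\nu$.

Now choose for $y$ an accumulation point of $F^{-1}(c(s))$ as $s\to\infty$. The set
\[
\{(Z,T,r)\mid Z\in B\cap V,\ r>0,\ T=F(Z)=c(1/r)\}
\]
is semianalytic in $V\times(\C\mathbb P^1)^\nu\times\R$, and $(y,c(\infty),0)$ lies in its closure. By the curve selection lemma there are $Z(\tau)$, $r(\tau)$, analytic at $\tau=0$, with $Z(0)=y$, $r(0)=0$, and $r(\tau)>0$, $Z(\tau)=F^{-1}(c(1/r(\tau)))$ for small $\tau>0$. So, for large $s$, the curve $F^{-1}(c(s))$ is a convergent power series in $s^{-1/l}$, for some positive integer $l$. This proves (2).
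\end{proof}

\begin{cor}\label{cor:sc}
In Theorem~\ref{thm:main}, each of {\rm(2)} and {\rm(3)} implies {\rm(4)}.
\end{cor}

\begin{proof}
For (3) this is clear, since a quadric is a model. Let $g$ be as in (2), and let $F_0$ be the coordinates of Lemma~\ref{lem:nf}, in which $g$ becomes the automorphism $\tilde g$ of $Q$. The formula $F=\tilde g^{-j}\circ F_0\circ g^j$, for $j$ large, defines a $CR$ isomorphism of the basin of attraction of the fixed point onto $Q$. Thus Proposition~\ref{prop:comp} applies.
\end{proof}

\section{Infinitesimal automorphisms of models}\label{sec:4}
\subsection{The Lie algebra of a quadric}
Let $\s=\bigoplus_{m\geq-2}\s_m$ be the real Lie algebra of the germs at $0$ of infinitesimal automorphisms of $Q_\Phi$, graded by the degree. It is finite dimensional by Lemma~\ref{lem:segre}. We identify $\s_{-2}=\{e\,\partial_w\mid e\in\R^k\}$ with $\R^k$. The space $\s_{-1}$ consists of the fields
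\[
X_v=v\,\partial_z+2i\Phi(z,v)\,\partial_w\quad(v\in\C^n),\qquad\text{and}\qquad[X_v,X_{iv}]=4\Phi(v,v).
\]
The elements of $\s_0$ are the fields $Az\,\partial_z+A'w\,\partial_w$ with $A'$ real and $A'\Phi(z,z)=2\re\Phi(Az,z)$. Such a field is determined by $A$, acts on $\s_{-1}$ by $X_v\mapsto-X_{Av}$, and generates a group preserving $\Gamma$.

The subalgebra $\s_{-2}+\s_{-1}$ is generated by $\s_{-1}$, and integrates to a group which is transitive on $Q_\Phi$. Hence no nonzero element of $\s_m$, with $m\geq0$, commutes with $\s_{-1}$.

The next lemma is known for the automorphisms of Siegel domains \cite{KMO70}. We give a direct proof for quadrics.

\begin{lem}\label{lem:rad}
The radical $\rad$ of $\s$ has no component of positive degree. Hence, for $m>0$, the Killing form embeds $\s_m$ into $\s_{-m}^*$, and $\s_m=0$ for $m\geq3$.
\end{lem}

\begin{proof}
The radical is graded. Taking brackets with $\s_{-1}$, we see that it suffices to prove $\rad_1=0$. Let $Y\in\rad_1$ and $e\in\Omega$. Write $[Y,e]=X_v$ and set $T=[Y,X_{iv}]\in\s_0$. Since $T\in[\s,\rad]$, the map $\ad T$ is nilpotent. By the Jacobi identity, $[T,e]=[X_v,X_{iv}]=4\Phi(v,v)\in\Gamma$. For $t\geq0$ the polynomial curve
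\[
e^{-t\ad T}e=e-\int_0^te^{-s\ad T}[T,e]\,ds
\]
therefore lies in the bounded set $\Gamma\cap(e-\Gamma)$. It is then constant, and so $v=0$.

Thus $Y$ commutes with $\s_{-2}$, and $Y=q(z)\partial_z+q'(z)\partial_w$, with $q$ quadratic and $q'$ cubic. The tangency condition is $\im q'(z)=2\re\Phi(q(z),z)$. Comparing bidegrees gives $q'=0$ and $q=0$. The last assertion follows because the kernel of the Killing form is contained in $\rad$.
\end{proof}

\begin{prop}\label{prop:sym}
If $\dim\s_2=k$, then $D_\Phi$ is symmetric.
\end{prop}

\begin{proof}
The Killing form puts $\s_2$ and $\s_{-2}$ in duality, and $\rad$ is orthogonal to $[\s,\s]\supset\s_2$. Hence $\rad_{-2}=0$. It follows that $\rad_{-1}=0$, and then that $\rad_0=0$. So $\s$ is semisimple.

We next show that the fields of $\s$ are complete on $D=D_\Phi$ (cf.\ \cite{TK83}). If $(z_0,w_0)\in\bar D$, write $\im w_0-\Phi(z_0,z_0)=\sum_{j=1}^k\Phi(v_j,v_j)$. There is a polynomial disc with center $(z_0,w_0)$ and boundary in $Q_\Phi$, whose $z$-component is $z_0+\sum\lambda^jv_j$. These discs are uniformly bounded when their centers are. For small times, the flow of $Y\in\s$ takes them to discs with boundary in $Q_\Phi$, whose centers lie in the closed convex set $\bar D$. Thus $\bar D$, and hence $D$, is invariant under the flow as long as this is defined in $\C^\nu$.

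The semisimple complex Lie algebra $\s+i\s$ contains the constant fields. Its subalgebra of fields vanishing at $0$ contains all fields of nonnegative degree, and so is parabolic. Therefore $\C^\nu$ is a Zariski open subset of a complex flag manifold $\mathrm X$, on which $Y$ is complete. Almost every real trajectory of $Y$ avoids $\mathrm X\setminus\C^\nu$, which has real codimension at least two. Hence the flow maps $D$ into the interior $D'$ of its closure in $\mathrm X$.

We have $D'\cap\C^\nu=D$. If $\xi\circ\Phi$ is positive definite, then $(\xi(w)+i)^{-1}$ maps $D$ into a disc having $0$ on its boundary. It extends holomorphically to $D'$, and has no zeros there by the open mapping theorem. Thus $w$ is locally bounded near each point of $D'$. So is $z$, because $|z|^2\leq C\im\xi(w)$ on $D$. Hence $D'=D$, and $Y$ is complete on $D$.

Finally, fix $e\in\Omega$. Along $\{z=0\}$, a field $Y\in\s_2$ equals $\beta(w,w)\partial_w$, for a real symmetric bilinear map $\beta$. If $\beta(e,e)=0$, then $Y$ belongs to the Lie algebra of the compact isotropy group of $(0,ie)\in D$. Then $\ad Y$ is both semisimple and nilpotent, and $Y=0$. So $Y\mapsto\beta(e,e)$ maps $\s_2$ onto $\R^k$. The value of $[e,Y]$ at $(0,ie)$ is $2i\beta(e,e)\partial_w$. These vectors, with the values of $\s_{-2}+\s_{-1}$, span the tangent space at $(0,ie)$. Every orbit contains such a point, and hence is open. Thus $D$ is homogeneous under a semisimple group. By the theorem of Borel and Koszul \cite{Bo54,Ko55}, it is symmetric.
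\end{proof}

\subsection{The extreme weights of a model}
Let $Q$ be a model, with Euler field $E$. Let $\g$ be the Lie algebra of the germs at $0$ of its infinitesimal automorphisms. It is finite dimensional and contains $E$, and so it is the sum of its subspaces $\g^c$ of weight $c$. Set
\[
a=\max a_i,\qquad d=\#\{j\mid b_j=2a\}.
\]
By (P), each $b_j$ is a sum of two of the $a_i$, and $d\geq1$.

\begin{prop}\label{prop:wt}
\begin{enumerate}
\item The weights of $\g$ belong to $[-2a,2a]$.
\item $\dim\g^{-2a}=d$ and $\dim\g^{2a}\leq d$.
\item If $\g^{2a}\neq0$, there is a $T\in\g$, vanishing at $0$, whose linear part acts on $H_0Q=\C^n$ as a nonzero projector. This projector commutes with $\mathrm{diag}(a_1,\dots,a_n)$, and vanishes on its eigenspaces with eigenvalue less than $a$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $E\in\s_0$, so that $\s$ too is the sum of its weight spaces $\s^c$. The weights of $\s_{-2}$ are the $-b_j$, and those of $\s_{-1}$ are the $-a_i$. The weights of $\s_0$ are differences of two of the $a_i$. The Killing form is invariant under $\ad E$. Hence, by Lemma~\ref{lem:rad}, the weights of $\s_1$ are among the $a_i$, and those of $\s_2$ are among the $b_j$, with no greater multiplicity. So all weights of $\s$ lie in $[-2a,2a]$, and
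\[
\s^{-2a}=\sum_{b_j=2a}\R\,\frac{\partial}{\partial w_j},\qquad\s^{2a}\subset\s_2,\qquad\dim\s^{2a}\leq d.
\]

The part of lowest degree $Y^\flat$ of a field $Y\in\g^c$ is tangent to $Q_\Phi$, and so belongs to $\s^c$. This gives $\dim\g^c\leq\dim\s^c$. On the other hand, $P$ has no linear terms and its components have weight at most $2a$. Therefore it does not depend on $\re w_j$ when $b_j=2a$, and $\s^{-2a}\subset\g$. This proves (1) and (2).

Let $0\neq Y\in\g^{2a}$. By \cite{Mo56}, $\s$ has a Levi subalgebra invariant under $\ad E$. It contains $\s^{2a}$, because $\rad\cap\s_2=0$. The graded form of the Jacobson-Morozov theorem yields an $X\in\s^{-2a}$ such that $Y^\flat$, $T^\flat=[Y^\flat,X]$ and $X$ form an $\mathfrak{sl}_2$-triple, with $[T^\flat,Y^\flat]=2Y^\flat$.

The field $T^\flat$ has degree $0$ and weight $0$. Let $A\neq0$ be its matrix on $\C^n$. The space $\s_{-1}$ is annihilated by $\ad X$ and by $(\ad Y^\flat)^2$, since $\s_{-3}=\s_3=0$. Hence $\ad T^\flat$ is diagonalizable on $\s_{-1}$, with eigenvalues in $\{0,-1\}$, and $A$ is a projector. If $X_v$ has weight $-a_i$ with $a_i<a$, then $[Y^\flat,X_v]\in\s_1$ has weight $2a-a_i>a$, and therefore vanishes. Thus $[T^\flat,X_v]=0$, that is, $Av=0$.

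Since $X\in\g$, the field $T=[Y,X]$ belongs to $\g$. It is the sum of $T^\flat$ and of terms of positive degree, and hence has the required properties.
\end{proof}

\section{Sources and sinks}\label{sec:5}
\subsection{Existence of a sink}
On a strictly pseudoconvex hypersurface, an infinitesimal automorphism preserves a metric wherever it is transversal to $HM$; this was exploited in \cite{We77,Lee96}. The identity \eqref{eq:trace} below plays a similar role in higher codimension.

\begin{prop}\label{prop:sink}
Let $M$ be compact with property {\rm(P)}. Let $E$ be an infinitesimal automorphism of $M$ which, in suitable coordinates at $p$, is the Euler field of a model with rational weights. Then $E$ vanishes at a point $y$ where all the eigenvalues of its linear part have negative real part.
\end{prop}

\begin{proof}
After multiplying $E$ by a constant, we may assume that the weights are integers. Let $\phi_t$ be its flow, and $B$ the set of the points which tend to $p$ as $t\to-\infty$. As in Corollary~\ref{cor:sc}, there is a $CR$ isomorphism $F:B\to Q$ onto the model, transforming the $\phi_t$ into the dilations.

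By a partition of unity we find a smooth section $\theta$ of $N^*M$ for which $|v|^2=\theta(\mathcal L(v))$ is a Hermitian metric on $HM$. Let $e_1,\dots,e_n$ be a smooth complex frame of $HM$ near $p$. The linear part of $E$ at $p$ is invertible. Hence the class of $E$ is a section of $NM$ that vanishes transversally at $p$. By the implicit function theorem, for small $\varepsilon>0$ there is an $x\in B$ with
\[
E_x\equiv\varepsilon\sum_i\mathcal L_x(e_i)\quad\bmod H_xM.
\]
The maps $\phi_t$ preserve $E$ and the Levi form. Therefore
\begin{equation}\label{eq:trace}
\varepsilon\sum_i|d\phi_t(e_i)|^2=\theta\big(E_{\phi_t(x)}\big)\qquad\text{for all }t\in\R.
\end{equation}

We have $F(\phi_t(x))=c(e^t)$ for a polynomial curve $c$. By Proposition~\ref{prop:comp}, $\phi_t(x)$ converges to a point $y$ as $t\to+\infty$, and its velocity $E_{\phi_t(x)}$ is $O(e^{-\delta t})$. Hence $E_y=0$ and, by \eqref{eq:trace}, the restriction of $d\phi_t$ to $H_xM$ is $O(e^{-\delta t/2})$.

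In a frame of $HM$ near $y$, this restriction is, for large $t$, a fundamental solution of a linear system $u'=\Lambda(t)u$. The matrix $\Lambda(t)$ converges to the linear part $\Lambda$ of $E$ on $H_yM$. By Perron's theorem (see \cite[Ch.~X, \S11]{Ha64}), the real part of each eigenvalue of $\Lambda$ is the exponential growth rate of some solution. These real parts are therefore at most $-\delta/2$. We conclude by \eqref{eq:sums}.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:main}}\label{sec:5.2}
It remains to show that (4) implies (1). Let $M$ be simply connected, with a $CR$ contraction at $p$. By Lemma~\ref{lem:segre}, the Lie algebra $\g$ of the global infinitesimal automorphisms of $M$ coincides with that of their germs at any given point.

Let $\mathcal E$ be the set of the $E\in\g$ which, in some coordinates centered at $p$, are the Euler field of a model with rational weights representing $(M,p)$. By Lemma~\ref{lem:nf}, $\mathcal E$ is not empty.

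\begin{lem}\label{lem:dual}
For every $E\in\mathcal E$, in the notation of Proposition~\ref{prop:wt}, we have $\dim\g^{2a}=d$.
\end{lem}

\begin{proof}
Let $\phi_t$ be the flow of $E$, and $y$ the point given by Proposition~\ref{prop:sink}. Then $\phi_1$ is a contraction at $y$. By Lemma~\ref{lem:nf}, the germ $(M,y)$ is a model, with an Euler field $E'\in\g$ and with invariants $a',d'$.

On the fields of $\g$ of weight $c$ for $E'$, the eigenvalues of $\phi_1^*$ have modulus $e^{-c}$. But $\phi_1^*=e^{\ad E}$ on $\g$. Hence these fields are exactly those of weight $-c$ for $E$.

We apply Proposition~\ref{prop:wt} at both points. The weight $-2a'$ occurs for $E'$, so that $2a'$ occurs for $E$, and $a'\leq a$. In the same way $a\leq a'$. Then $d'=\dim\g^{2a}\leq d$ and, in the same way, $d\leq d'$.
\end{proof}

Choose $E\in\mathcal E$ for which the smallest weight $a_*=\min a_i$ has the largest possible multiplicity among $a_1,\dots,a_n$. We claim that $a_*=a$.

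By Lemma~\ref{lem:dual}, $\g^{2a}\neq0$. Let $T$ be given by Proposition~\ref{prop:wt}(3), and suppose that $a_*<a$. The field $E_1=E-(a-a_*)T\in\g$ vanishes at $p$. Its eigenvalues on $H_pM$ are obtained from $a_1,\dots,a_n$ by replacing at least one occurrence of $a$ by $a_*$. By \eqref{eq:sums}, its eigenvalues on $N_pM$ are positive and rational too. Thus its flow at time $-1$ is a contraction at $p$. Lemma~\ref{lem:nf} then gives an element of $\mathcal E$ whose weights are these eigenvalues. For this element $a_*$ is still the smallest weight, and has a larger multiplicity. This contradiction proves the claim.

So $a_i=a$ and $b_j=2a$ for all $i,j$. The polynomial $P$ is then homogeneous of degree $2$, and $(M,p)$ is the germ of the quadric $Q_\Phi$. Moreover $\g=\s$ and $d=k$. By Lemma~\ref{lem:dual}, $\dim\s_2=k$, and by Proposition~\ref{prop:sym}, $D_\Phi$ is symmetric.

Let $S$ be the Shilov boundary of its Harish-Chandra realization. By \S\ref{sec:1.2}, it has property (P) and contains $Q_\Phi$ as an open subset. By Proposition~\ref{prop:comp}, it is simply connected. Hence $\s$ is the Lie algebra of the global infinitesimal automorphisms of both $S$ and $M$. The simply connected Lie group $\mathbf G$ with Lie algebra $\s$ acts on these two compact manifolds, and is transitive on $S$.

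The isotropy subgroup of $0\in Q_\Phi\subset S$ is connected, because $S$ is simply connected. Therefore it fixes $p$. We obtain an equivariant map $S\to M$, extending the identification of the germs $(S,0)$ and $(M,p)$. It is a local $CR$ isomorphism, and hence a covering. As $M$ is simply connected, it is an isomorphism. \qed

\section{Applications and examples}\label{sec:6}
\subsection{Compactifications of quadrics}
Under the equivalent conditions of Theorem~\ref{thm:main}, $M$ is homogeneous, and is a symmetric $CR$ manifold by \cite{KZ00}. The inner derivation defined by $iz\,\partial_z\in\s_0$ gives its $CR$ algebra the $J$-property of \cite{AMN}.

Medori and Nacinovich \cite{MN00} showed that a standard $CR$ manifold is compact only when its Levi-Tanaka algebra is semisimple. For quadrics with property (P), we can exclude every other compactification as well.

\begin{cor}
For a quadric $Q_\Phi$ with property {\rm(P)}, the following are equivalent:
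\begin{enumerate}
\item $D_\Phi$ is symmetric;
\item $Q_\Phi$ is isomorphic to an open subset of a compact $CR$ manifold with property {\rm(P)};
\item the germ $(Q_\Phi,0)$ occurs at some point of a compact $CR$ manifold with property {\rm(P)} and finite fundamental group.
\end{enumerate}
The manifold in {\rm(2)}, and the universal covering of the one in {\rm(3)}, are isomorphic to the Shilov boundary of the bounded symmetric domain equivalent to $D_\Phi$.
\end{cor}

\begin{proof}
By \S\ref{sec:1.2}, (1) implies (2), and by Proposition~\ref{prop:comp}, (2) implies (3). Under (3), the universal covering is a Shilov boundary by Theorem~\ref{thm:main}. Its Levi form is equivalent to $\Phi$, and this gives (1).
\end{proof}

Likewise, a model whose germ at $0$ is not equivalent to a quadric, such as that of Example~\ref{ex:model}, never occurs in a compact manifold with property (P) and finite fundamental group.

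\subsection{Algebraic $CR$ manifolds}
For the algebraic $CR$ manifolds of \cite[\S4]{AMN}, a local contraction suffices without topological assumptions.

\begin{cor}
Let $M$ be a compact algebraic $CR$ manifold with property {\rm(P)}, admitting a $CR$ contraction at some point. Then $\pi_1(M)$ is finite, and the universal covering of $M$ is the Shilov boundary of a bounded symmetric domain.
\end{cor}

\begin{proof}
Let $F$ be a local equivalence of $M$ with a model. By \cite{BER96}, a local biholomorphism between real algebraic generic submanifolds, which are minimal and holomorphically nondegenerate, is algebraic. Hence the pullback $E$ of the Euler field by $F$ has algebraic components. By Lemma~\ref{lem:segre}, $E$ continues along all paths of $M$, and being algebraic it has finitely many branches. Thus it defines a global field on a finite covering of $M$. The flow of this field shows that the covering satisfies condition (2) of Theorem~\ref{thm:main}.
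\end{proof}

\subsection{Examples}
\begin{exam}
The quotient of $Q_\Phi\setminus\{0\}$ by the group generated by $(z,w)\mapsto(2z,4w)$ is compact, has property (P), and admits a contraction at each point. Its fundamental group is infinite. So the topological assumption in condition (4) of Theorem~\ref{thm:main} cannot be dropped.

The hypersurface $\{|z|^4+|w|^2=1\}\subset\C^2$ has an automorphism which is a contraction at $(0,1)$, and is not a sphere. So strict pseudoconvexity cannot be weakened to pseudoconvexity and finite type.
\end{exam}

\begin{exam}\label{ex:noncompact}
In condition (2), the contraction cannot be replaced by the noncompactness of the automorphism group. The product of a sphere with any compact manifold with property (P) shows this. We give an example which is not a product.

Let $m\geq2$, and let $S$ be the Shilov boundary consisting of the linear isometries $Z:\C^2\to\C\oplus\C^{2m}$. Its complex tangent space at $Z$ is $\mathrm{Hom}(\C^2,R)$, where $R$ is the orthogonal complement of the image of $Z$. Its Levi form is, up to a factor, $\dot Z\mapsto\dot Z^*\dot Z$. Let $v_1,v_2\in\C^{2m}$ be the projections of the columns of $Z$; they are not both zero. With $\omega$ the standard complex symplectic form of $\C^{2m}$, set
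\[
M=\{Z\in S\mid\omega(v_1,v_2)=0\}.
\]
For $Z\in M$, the vectors representing the functionals $\omega(\cdot,v_i)$ belong to $R$. Hence the differential of $\omega(v_1,v_2)$ on $\mathrm{Hom}(\C^2,R)$ is a nonzero tensor, whose rank is that of the pair $(v_1,v_2)$. Thus $M$ is a compact $CR$ manifold of codimension $4$.

The convex hull of the values of its Levi form is everywhere the cone of the positive semidefinite $2\times2$ matrices. So $M$ has property (P). Since this cone is irreducible, $M$ is not a product of manifolds with property (P). Viewing $S$ as the manifold of the isotropic planes in $\C^{2,2m+1}$, we see that $\mathbf{SU}(2,1)$ acts nontrivially on $M$. Therefore the automorphism group of $M$ is not compact.

The kernels of the extreme semidefinite scalar Levi forms are the spaces $\{\dot Z\in H_ZM\mid\dot Ze=0\}$, for $0\neq e\in\C^2$. They all have dimension $2m-2$ when $v_1,v_2$ are independent. Otherwise one of them has dimension $2m-1$. Both cases occur, and so $M$ is not even locally homogeneous.
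\end{exam}

\end{document}
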